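\documentclass[11pt, reqno]{amsart}
\usepackage{amsfonts,amssymb,amsthm,amsmath,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}
\title{Singular area minimizers in lens spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that in every odd dimension at least nine there are round lens spaces in which every least area hypersurface in the non-zero mod $2$ homology class is singular. The minimizer is unique up to isometry and its singular set has codimension seven. These appear to be the first singular homologically area-minimizing hypersurfaces in a closed manifold of constant curvature, or in any closed Einstein or locally symmetric manifold. We also obtain locally symmetric examples in integral homology.
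\end{abstract}
\maketitle

\section{Introduction}

Every homology class of codimension one in a closed Riemannian manifold contains a cycle of least area. In 1970, H. Federer \cite{F} bounded the size of its singular set:

\begin{thm}[Federer (1970)]\label{federer}
An area-minimizing integral or mod $2$ cycle of dimension $n$ in a Riemannian $(n+1)$-manifold is a smooth embedded hypersurface away from a closed set of dimension at most $n-7$. This set is empty if $n\leq 6$.
\end{thm}

The bound is sharp for the problem with boundary. Indeed, in 1969 E. Bombieri, E. De Giorgi and E. Giusti \cite{BDG} proved that the Simons cone
\begin{equation}
\mathbf{C}=\{(x,y)\in\mathbb{R}^4\times\mathbb{R}^4\;|\;|x|=|y|\}
\end{equation}
is area-minimizing.

Closed examples came thirty years later. In 1999, N. Smale \cite{Sm2} found homological minimizers with isolated singularities. He began with a singular minimal hypersurface and altered the ambient metric until the hypersurface became minimizing. The metric is likewise built around the singularities in the work of L. Simon \cite{Si3} and Z. Liu \cite{L} on fractal singular sets, and in that of K. Marshall-Stevens and G. Niu \cite{MN} on isoperimetric regions. In the other direction, minimizers in integral homology are smooth for generic metrics in ambient dimension at most eleven (\cite{Sm1}, \cite{CMS}, \cite{CMSW}). One is thus led to ask whether singularities ever occur for a standard metric:

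\begin{question}\label{q}
Can a homologically area-minimizing hypersurface in a closed manifold of constant curvature be singular? Can this happen in any closed Einstein or locally symmetric manifold?
\end{question}

We do not know where this question was first raised, and to our knowledge all of its cases were open. In this paper we show that the answer is yes.

If $q_1,\dots,q_d$ are relatively prime to $p$, the lens space $L(p;q_1,\dots,q_d)$ is the quotient of the unit sphere in $\mathbb{C}^d$ by the diagonal matrix with entries $e^{2\pi iq_j/p}$. It is always given the round metric. When $p$ is even, its mod $2$ homology in codimension one is $\mathbb{Z}_2$.

We prove the following:

\begin{thm}\label{main}
Fix $\ell\geq 1$ and let $n=2\ell+6$. For every sufficiently large $k$, the $(n+1)$-dimensional lens space
\begin{equation}
L_k=L(4k^2;\,1,\,1,\,2k^2+1,\,2k^2+1,\,\underbrace{2k+1,\dots,2k+1}_{\ell})
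\end{equation}
contains a mod $2$ cycle $\overline{\Sigma}_k$ with the following properties:
\begin{enumerate}[(i).]
\item $\overline{\Sigma}_k$ has least area in the non-zero class of $H_n(L_k;\mathbb{Z}_2)$. \label{i1}
\item Every cycle of least area in this class is the image of $\overline{\Sigma}_k$ under an isometry of $L_k$. \label{i2}
\item The singular set of $\overline{\Sigma}_k$ is a totally geodesic submanifold of dimension $n-7$, along which the tangent cone is $\mathbf{C}\times\mathbb{R}^{n-7}$. \label{i3}
\item $\mbox{Area}(\overline{\Sigma}_k)=\dfrac{15\pi}{32}\cdot\dfrac{|\Sph^n|}{4k^2}$. \label{i4}
\end{enumerate}
\end{thm}

By item (\ref{i3}), the singular set is as large as Theorem \ref{federer} allows. The range of dimensions is also optimal:

\begin{cor}\label{dims}
There is a spherical space form of dimension $d$ containing a singular hypersurface of least area in its mod $2$ homology class if and only if $d$ is odd and $d\geq 9$.
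\end{cor}

The phenomenon is not special to mod $2$ coefficients:

\begin{thm}\label{integral}
For each $q\geq 1$ there are a closed non-orientable manifold $M$ locally isometric to $\Sph^9\times\mathbb{R}^q$ and a class in $H_{8+q}(M;\mathbb{Z})$ in which every mass-minimizing integral cycle is singular.
\end{thm}

The idea comes from recent work of J. Bernstein and D. Ketover \cite{BK}. They start from one of Lawson's ruled surfaces in $\Sph^3$, whose sheets cross along a great circle and are permuted as one travels around it. They keep a large finite subgroup of its symmetries and minimize area equivariantly. They also observe that mod $2$ homology in lens spaces forces such minimizers to exist and to be non-orientable. Their minimizers are smooth, and converge to the singular surface as the order of the group grows.

We apply this procedure with the crossing sheets replaced by the Simons cone. Our cyclic group acts freely, and its generator moves a short distance along the singular set while exchanging the two sides of the cone. As in \cite{BK}, the minimizers converge to the singular model. The difference is that they eventually \emph{coincide} with it. Roughly speaking, the smoothings of $\mathbf{C}$ found in \cite{BDG} and by R. Hardt and L. Simon \cite{HS} lie on one side of the cone, and the twist leaves no consistent choice of side.

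The proof has two steps. As $k\to\infty$ the cyclic groups fill out a two-dimensional group, and we first solve the minimization problem for this group. By slicing, it reduces to the isoperimetric problem in $\mathbb{RP}^7$, which was solved by C. Viana \cite{V2}. Next, if the minimizers differed from the model, their normalized difference would converge to a Jacobi field. A barrier limits the growth of this field near the singular set. The twist then forces it to come from a rotation, which can be removed. The second step follows the scheme of W. Allard and F. Almgren \cite{AA} and Simon \cite{Si2}. In dimension three, limits of lens spaces of large order were used by Viana \cite{V1} and Ketover \cite{K}.

In Section \ref{modelsection} we study the singular model. Theorem \ref{main} is proved in Section \ref{mainsection} and Theorem \ref{integral} in Section \ref{integralsection}. In Section \ref{dimsection} we prove Corollary \ref{dims} and describe what the construction gives in dimensions five and seven. Section \ref{questionsection} lists some open questions.

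\section{The singular model}\label{modelsection}

Fix $\ell\geq1$, set $n=2\ell+6$, and write
\begin{equation}
\Sph^{n+1}=\{(x,y,w)\in\mathbb{C}^2\times\mathbb{C}^2\times\mathbb{C}^\ell\;|\;|x|^2+|y|^2+|w|^2=1\}.
\end{equation}
Put $z=(x,y)$ and $r=|z|$, and let $\langle\cdot,\cdot\rangle$ denote the real inner product. Define
\begin{equation}
E_0=\{|x|>|y|\},\qquad \Sigma_0=\partial E_0=\{|x|=|y|\},\qquad S=\{r=0\}.
\end{equation}
The hypersurface $\Sigma_0$ is the link of $\mathbf{C}\times\mathbb{C}^\ell$. It is smooth and minimal away from the great sphere $S$ of dimension $n-7$, with unit normal $\nu=(x,-y,0)/r$. Along $S$ its tangent cone is $\mathbf{C}\times\mathbb{R}^{n-7}$.

Sets are identified when they agree almost everywhere. We write $E^c$ for the complement of $E$ and $P(E)$ for its perimeter.

\subsection{Symmetries}
Let $\mathbb{T}$ be the torus of rotations
\begin{equation}
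t_{\alpha,\beta}(z,w)=(e^{i\alpha}z,e^{i\beta}w),
\end{equation}
and let $\sigma(x,y,w)=(y,x,w)$. Together they generate a compact abelian group $G$. We call a set $E$ \emph{$G$-odd} if it is $\mathbb{T}$-invariant and $\sigma(E)=E^c$. Similarly a function $u$ is $G$-odd if it is $\mathbb{T}$-invariant and $u\circ\sigma=-u$. The set $E_0$ is $G$-odd.

Let $Z$ be the compact group of unitary maps of the variable $z\in\mathbb{C}^4$ that commute with $\sigma$. It commutes with $G$ and preserves $r$.

For $\zeta=e^{2\pi i/(4k^2)}$ define $\tau_k\in G$ by
\begin{equation}\label{tau}
\tau_k(x,y,w)=(\zeta y,\zeta x,\zeta^{2k+1}w).
\end{equation}
Its eigenvalues are $\zeta$ and $-\zeta=\zeta^{2k^2+1}$, each with multiplicity two, and $\zeta^{2k+1}$ with multiplicity $\ell$. These are primitive roots of unity of order $4k^2$. Thus $\tau_k$ generates a free action with quotient isometric to $L_k$.

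\begin{lemma}\label{dense}
As $k\to\infty$ we have $\tau_k\to\sigma$, and every element of $\mathbb{T}$ is a limit of even powers of $\tau_k$.
\end{lemma}

\begin{proof}
We have $\tau_k=\sigma\circ t_{\alpha,\beta}$ with $\alpha=\pi/(2k^2)$ and $\beta=\alpha+\pi/k$, which gives the first claim. The two angles of $\tau_k^{2j}\in\mathbb{T}$ differ by $2\pi j/k$, while $\tau_k^{2k}=t_{\pi/k,\pi/k}$. Products of these elements come within $O(1/k)$ of every point of $\mathbb{T}$.
\end{proof}

\subsection{Area}
Let $H=\{(r,w)\;|\;r>0,\ r^2+|w|^2=1\}$ be the open hemisphere of dimension $2\ell$ with its round metric $h$. Using $z/r$ as the first coordinate, we have
\begin{equation}\label{warp}
\Sph^{n+1}\setminus S=\Sph^7\times H\quad\mbox{with metric}\quad r^2g_{\Sph^7}+h.
\end{equation}
In these coordinates $\Sigma_0\setminus S=\Lambda\times H$, where
\begin{equation}
\Lambda=\Sph^3(1/\sqrt2)\times\Sph^3(1/\sqrt2),\qquad |\Lambda|=\frac{\pi^4}{2}=\frac32|\Sph^7|=\frac{15\pi}{32}|\Sph^6|.
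\end{equation}
Since $\Sph^6\times H$ has full measure in a great sphere, we get
\begin{equation}\label{area}
P(E_0)=|\Lambda|\int_Hr^6=\frac{15\pi}{32}|\Sph^n|.
\end{equation}

\subsection{Jacobi fields}
We next show that an odd Jacobi field of moderate growth is a rotation.

\begin{lemma}\label{jacobi}
Let $u$ be a $G$-odd Jacobi field on $\Sigma_0\setminus S$ with $|u|\leq Cr^{-9/4}$. Then $u=\langle K,\nu\rangle$ for a Killing field $K$ in the Lie algebra of $Z$.
\end{lemma}

\begin{proof}
On $\Sigma_0\setminus S$ we have $|A|^2=6/r^2$, so the Jacobi equation is
\begin{equation}
r^{-2}(\Delta_\Lambda u+6u)+r^{-6}\dv_h(r^6\nabla_hu)+nu=0.
\end{equation}
From $\Delta_hr=-2\ell r$ and $|\nabla_hr|^2=1-r^2$ we get
\begin{equation}
r^{-6}\dv_h(r^6\nabla_hr)=\frac6r-nr.
\end{equation}
Hence $v=u/r$ satisfies
\begin{equation}\label{veq}
r^6(\Delta_\Lambda v+12v)+\dv_h(r^8\nabla_hv)=0.
\end{equation}

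The product of spherical harmonics of degrees $i$ and $j$ on the two factors of $\Lambda$ has eigenvalue $2i(i+2)+2j(j+2)$. On each slice $\Lambda\times\{\mbox{pt}\}$ the function $v$ is invariant under $t_{\pi,0}$, so only terms with $i+j$ even occur. It is odd under $\sigma$, so the constant term vanishes. Thus on each slice
\begin{equation}\label{poincare}
Q:=\int_\Lambda\big(|\nabla_\Lambda v|^2-12v^2\big)\geq0,
\end{equation}
with equality only if $v$ is a real bilinear form in $x$ and $y$.

Let $\eta=\eta(r)$ vanish for $r\leq\varepsilon$, equal $1$ for $r\geq2\varepsilon$, and satisfy $|\eta'|\leq2/\varepsilon$. Multiplying \eqref{veq} by $\eta^2v$ and integrating against the product measure, we obtain
\begin{equation}\label{cacc}
\int_H\eta^2r^6Q+\frac12\int_{\Lambda\times H}\eta^2r^8|\nabla_hv|^2\leq2\int_{\Lambda\times H}r^8v^2|\nabla_h\eta|^2.
\end{equation}
We have $r^8v^2\leq C^2r^{3/2}$, and $\{\varepsilon\leq r\leq2\varepsilon\}\subset H$ has measure $O(\varepsilon)$. So the right side of \eqref{cacc} is $O(\varepsilon^{1/2})$. Letting $\varepsilon\to0$ shows that $\nabla_hv=0$ and $Q=0$. Therefore $u=\langle Tx,y\rangle/r$ for a fixed real $4\times4$ matrix $T$.

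This is the normal component of the Killing field $\frac12(T^{t}y,-Tx,0)$. Let $K$ be the average of that field over $G$. Since the vector field $u\nu$ is $G$-invariant, we still have $\langle K,\nu\rangle=u$. Moreover $K$ acts only on $z$ and commutes with $G$, so it lies in the Lie algebra of $Z$.
\end{proof}

\subsection{A barrier}
Set $m=13/4$ and
\begin{equation}
F=(|x|^2-|y|^2)\,r^{m-2}.
\end{equation}
The function $F$ is continuous, $G$-odd and smooth away from $S$, and its zero set is $\Sigma_0$. In $\mathbb{R}^8$ the choice $m=4$ gives the function used by G. De Philippis and E. Paolini \cite{DP}. We need a smaller exponent in order to absorb the curvature of the sphere and to apply Lemma \ref{jacobi}.

\begin{lemma}\label{barrier}
Along $\Sigma_0\setminus S$ there holds $|\nabla F|=2r^{9/4}$. Moreover there is $r_0\in(0,1)$ so that $\nabla F\neq0$ and
\begin{equation}
\dv\Big(\frac{\nabla F}{|\nabla F|}\Big)>0\quad\mbox{on }\{F>0\}\cap\{r<r_0\}.
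\end{equation}
\end{lemma}

\begin{proof}
Write $r=\sin\rho$, $|x|=r\cos\theta$ and $|y|=r\sin\theta$, and put
\begin{equation}
c=\cos2\theta,\quad s=\sin2\theta,\quad \mu=m\cos\rho,\quad W=\sqrt{\mu^2c^2+4s^2}.
\end{equation}
Then $F=r^mc$. In the orthonormal frame $\partial_\rho$, $r^{-1}\partial_\theta$ its gradient is $r^{m-1}(\mu c,-2s)$. This gives the first claim, and shows that $\nabla F\neq 0$ for $0<r<1$.

The volume density in $(\rho,\theta)$ is a constant times $s^3\sin^7\rho\,\cos^{2\ell-1}\rho$. The divergence in question is therefore
\begin{equation}\label{div}
\partial_\rho\Big(\frac{\mu c}{W}\Big)+\big(7\cot\rho-(2\ell-1)\tan\rho\big)\frac{\mu c}{W}-\frac{2}{rs^3}\,\partial_\theta\Big(\frac{s^4}{W}\Big).
\end{equation}
Using $\partial_\rho\mu=-mr$ and $\partial_\theta W=-2cs(\mu^2-4)/W$, we find that \eqref{div} equals $c/(rW^3)$ times
\begin{equation}\label{bracket}
\big(7\mu\cos\rho-(2\ell-1)\mu r\tan\rho-16\big)W^2-4(\mu^2-4)s^2-4mr^2s^2.
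\end{equation}
By continuity this also holds where $s=0$. As $r\to0$, the expression \eqref{bracket} converges uniformly in $\theta$ to
\begin{equation}
(7m-16)m^2c^2+4(m-3)(4-m)s^2.
\end{equation}
Since $3<m<4$, this has a positive lower bound.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{mainsection}

\subsection{Set up}
We use the standard theory of perimeter minimizers and stationary varifolds as presented in \cite{M} and \cite{Si1}.

A mod $2$ cycle of dimension $n$ and finite area in $L_k$ lifts to the boundary of a set $E\subset\Sph^{n+1}$ of finite perimeter. This set is unique up to taking complements, and the area of the cycle is $P(E)/(4k^2)$. Either $\tau_k(E)=E$ or $\tau_k(E)=E^c$, and the first case occurs exactly when the cycle bounds in $L_k$. Thus minimizing area in the non-zero class amounts to minimizing $P(E)$ subject to
\begin{equation}\label{odd}
\tau_k(E)=E^c.
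\end{equation}
We call a solution a \emph{$k$-minimizer}. The set $E_0$ satisfies \eqref{odd}, so $k$-minimizers exist by compactness and have perimeter at most $P(E_0)$. The group $Z$ takes $k$-minimizers to $k$-minimizers and acts on $L_k$ by isometries.

Let $\overline{\Sigma}_k$ be the image of $\Sigma_0$ in $L_k$. Items (\ref{i3}) and (\ref{i4}) follow from the description of $\Sigma_0$ and \eqref{area}. Items (\ref{i1}) and (\ref{i2}) follow from:

\begin{prop}\label{exact}
For $k$ large, the boundary of every $k$-minimizer is $R(\Sigma_0)$ for some $R\in Z$.
\end{prop}

Here the boundary $\Sigma$ of $E$ means the support of its perimeter measure. Since the action is free, any modification of $E$ in a small ball extends to a set satisfying \eqref{odd}. So a $k$-minimizer minimizes perimeter in small balls, and in particular $\Sigma$ is stationary. If $\Sigma$ touches a smooth hypersurface from one side, then its tangent cones at the point of contact lie in a half-space. They are therefore flat, and the point is regular.

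For a compact set $\Sigma\subset\Sph^{n+1}$ let
\begin{equation}
\delta(\Sigma)=\max_\Sigma|F|.
\end{equation}

\begin{lemma}\label{maxp}
If $\Sigma$ is the boundary of a $k$-minimizer and $\delta(\Sigma)>0$, then $\delta(\Sigma)$ is attained in $\{r\geq r_0\}$.
\end{lemma}

\begin{proof}
Suppose that it is attained at a point $X$ with $r<r_0$. Applying $\tau_k$ if necessary, we may assume $F(X)>0$. Then $\Sigma$ touches a smooth level set of $F$ from one side at $X$. So $X$ is a regular point and the two tangent planes agree. Since $\Sigma$ is minimal, at $X$ we have
\begin{equation}
0\geq\Delta_\Sigma F=\operatorname{tr}_{T_X\Sigma}\nabla^2F=|\nabla F|\dv\Big(\frac{\nabla F}{|\nabla F|}\Big).
\end{equation}
This contradicts Lemma \ref{barrier}.
\end{proof}

\subsection{The limiting problem}
We need the following result from \cite{V2}:

\begin{thm}[Viana (2023)]\label{viana}
Every solution of the isoperimetric problem in a round real projective space is a tubular neighborhood of a projective subspace (possibly a point).
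\end{thm}

\begin{lemma}\label{slice}
Suppose $\Omega\subset\Sph^7$ has half of the total volume and $\Omega=-\Omega$. Then $P(\Omega)\geq|\Lambda|$. Equality holds only if $\Omega$ is congruent to $\{|x|>|y|\}$.
\end{lemma}

\begin{proof}
By Theorem \ref{viana}, up to congruence a set of least perimeter among such $\Omega$ has the form
\begin{equation}
\{(z',z'')\in\Sph^7\subset\mathbb{R}^a\times\mathbb{R}^{8-a}\;|\;|z'|<\sin\theta\}.
\end{equation}
Passing to the complement, we may assume $1\leq a\leq4$. After division by $|\Sph^7|$, the perimeter of this set is $f_a(\theta)$ and its volume is $\int_0^\theta f_a$, where
\begin{equation}
f_a(\theta)=c_a\sin^{a-1}\theta\cos^{7-a}\theta,\qquad(c_1,c_2,c_3,c_4)=\Big(\frac{32}{5\pi},\,6,\,\frac{32}{\pi},\,12\Big).
\end{equation}
Define $\theta_a$ by $\int_0^{\theta_a}f_a=\frac12$. Then $\theta_4=\pi/4$ and $f_4(\theta_4)=\frac32$. It remains to check that $f_a(\theta_a)>\frac32$ for $a=1,2,3$.

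For $a=1$ we use $\cos^6\theta\geq1-3\theta^2$. Since $0.28-0.28^3>5\pi/64$, we get $\theta_1<0.28$. Thus $f_1(\theta_1)>\frac{32}{5\pi}\cdot0.76>\frac32$.

For $a=2$ we have $\cos^6\theta_2=\frac12$. Since $2^{1/3}>\frac54$, this gives
\begin{equation}
f_2(\theta_2)=3\tan\theta_2=3\sqrt{2^{1/3}-1}>\frac32.
\end{equation}

For $a=3$ we have
\begin{equation}
\int_0^\theta f_3=\frac2\pi\Big(\theta-\frac{\sin4\theta}{4}+\frac{\sin^32\theta}{3}\Big).
\end{equation}
The term in parentheses is less than $0.74$ when $\sin^2\theta=\frac13$, and greater than $0.80$ when $\sin^2\theta=\frac9{25}$. As $\pi/4$ lies between these values, $\frac13<\sin^2\theta_3<\frac9{25}$. The function $t(1-t)^2$ decreases on $[\frac13,1]$, and so
\begin{equation}
f_3(\theta_3)>\frac{32}{\pi}\cdot\frac9{25}\Big(\frac{16}{25}\Big)^2>\frac{4.718}{\pi}>\frac32.\qedhere
\end{equation}
\end{proof}

\begin{prop}\label{limit}
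If $E\subset\Sph^{n+1}$ is $G$-odd, then $P(E)\geq P(E_0)$. Equality holds only if $E=R(E_0)$ for some $R\in Z$.
\end{prop}

\begin{proof}
We may assume $P(E)<\infty$. In the coordinates \eqref{warp}, let $E_b\subset\Sph^7$ be the slice of $E$ over $b\in H$. For almost every $b$, this slice is invariant under $t_{\pi,0}$ and is sent to its complement by $\sigma$. Thus Lemma \ref{slice} applies to it. Let $\nu'$ be the component of the unit normal of $E$ tangent to the $\Sph^7$ factor. By the coarea formula on the reduced boundary and \eqref{area},
\begin{equation}
P(E)\geq\int_{\partial^*E\setminus S}|\nu'|=\int_Hr^6P(E_b)\geq P(E_0).
\end{equation}

Suppose that equality holds. Then the normal has no component along $H$, so the characteristic function of $E$ is constant along $H$. By Lemma \ref{slice}, $E=\{\langle Bz,z\rangle>0\}$ for a symmetric involution $B$ of $\mathbb{R}^8$ with trace zero. The set $E$ determines $B$, because the unit vectors fixed by $B$ are the points of a slice farthest from its boundary. Since $E$ is $G$-odd, it follows that $B$ is unitary and $\sigma B=-B\sigma$.

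Thus $B$ exchanges the eigenspaces $V_+$ and $V_-$ of $\sigma$ in $\mathbb{C}^4$. So does the map $B_0(x,y)=(x,-y)$, which defines $E_0$. Let $R$ be the identity on $V_+$ and $BB_0$ on $V_-$. Then $R\in Z$ and $RB_0R^{-1}=B$.
\end{proof}

\subsection{Convergence}

\begin{lemma}\label{conv}
Let $E_k$ be $k$-minimizers with boundaries $\Sigma_k$, for a sequence of $k\to\infty$. Along a subsequence there is $R\in Z$ so that $\Sigma_k\to R(\Sigma_0)$ as varifolds and in the Hausdorff sense. The convergence is smooth with multiplicity one on compact subsets of $\Sph^{n+1}\setminus S$.
\end{lemma}

\begin{proof}
Since $P(E_k)\leq P(E_0)$, a subsequence converges in $L^1$ to a set $E$. By \eqref{odd} and Lemma \ref{dense}, $E$ is $G$-odd. Proposition \ref{limit} and lower semicontinuity give
\begin{equation}
P(E_0)\leq P(E)\leq\liminf P(E_k)\leq\limsup P(E_k)\leq P(E_0).
\end{equation}
Hence $E=R(E_0)$ for some $R\in Z$, and the area measures of $\Sigma_k$ converge to that of $R(\Sigma_0)$. As the $\Sigma_k$ are stationary, the monotonicity formula gives Hausdorff convergence. Allard's regularity theorem gives smooth convergence with multiplicity one near each regular point of the limit. The limiting measure has no mass on $S$, so the varifolds converge as well.
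\end{proof}

\subsection{Rigidity}
We now prove Proposition \ref{exact}. Suppose that it fails for $k$-minimizers $E_k$ with boundaries $\Sigma_k$, where $k\to\infty$. Since $Z$ is compact, after moving each $E_k$ by an element of $Z$ we may assume
\begin{equation}\label{best}
\delta_k:=\delta(\Sigma_k)\leq\delta(R(\Sigma_k))\quad\mbox{for all }R\in Z.
\end{equation}
If $\delta_k=0$, then $\Sigma_k\subset\Sigma_0$. The complement of $\Sigma_0$ has two components, so \eqref{odd} would force $E_k$ to be $E_0$ or $E_0^c$. Thus $\delta_k>0$.

By Lemma \ref{conv} we may assume $\Sigma_k\to R(\Sigma_0)$. Then $\delta(R^{-1}(\Sigma_k))\to0$, and so $\delta_k\to0$ by \eqref{best}. It follows that $F$ vanishes on $R(\Sigma_0)$, that is, $R(\Sigma_0)=\Sigma_0$.

Over any compact subset of $\Sigma_0\setminus S$, the hypersurface $\Sigma_k$ is therefore, for large $k$, the normal graph of a function $u_k$, and $u_k\to0$ smoothly. Since $|F|\leq\delta_k$ on $\Sigma_k$, the first claim of Lemma \ref{barrier} gives
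\begin{equation}
|u_k|\leq\Big(\frac12+o(1)\Big)\,\delta_k\,r^{-9/4}
\end{equation}
uniformly on compact subsets. Both hypersurfaces are minimal, so $u_k$ solves a homogeneous linear elliptic equation whose coefficients converge smoothly to those of the Jacobi operator. By interior estimates, a subsequence of $u_k/\delta_k$ converges locally smoothly to a Jacobi field $u$ on $\Sigma_0\setminus S$ with $|u|\leq\frac12r^{-9/4}$.

The map $\tau_k$ preserves $\Sigma_k$ and $\Sigma_0$ and reverses $\nu$. Hence $u_k\circ\tau_k=-u_k$, and $u$ is $G$-odd by Lemma \ref{dense}. Lemma \ref{jacobi} now gives $u=\langle K,\nu\rangle$ with $K$ in the Lie algebra of $Z$. Set
\begin{equation}
\Sigma_k'=\exp(-\delta_kK)(\Sigma_k).
\end{equation}
This is again the boundary of a $k$-minimizer. Over compact subsets of $\Sigma_0\setminus S$ it is the graph of
\begin{equation}
u_k-\delta_k\langle K,\nu\rangle+O(\delta_k^2)=o(\delta_k).
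\end{equation}
Thus $|F|=o(\delta_k)$ on $\Sigma_k'\cap\{r\geq r_0\}$. By Lemma \ref{maxp} we get $\delta(\Sigma_k')=o(\delta_k)$, which contradicts \eqref{best}. This proves Proposition \ref{exact}, and with it Theorem \ref{main}.

\section{Integral homology}\label{integralsection}

A one-sided hypersurface can be orientable when the ambient manifold is not. We use this to prove Theorem \ref{integral}.

Take $\ell=1$, and let $Y=(\mathbb{R}/2\pi\mathbb{Z})^q$ be a flat torus. Let $\Gamma_k$ be the group of isometries of $\Sph^9\times Y$ generated by the translations of $Y$ by $\frac{2\pi}{k}\mathbb{Z}^q$ and by
\begin{equation}
\hat\tau_k(X,s_1,s_2,\dots,s_q)=(\tau_k(X),-s_1,s_2,\dots,s_q).
\end{equation}
An element of $\Gamma_k$ either has no fixed point on the first factor or is a translation of $Y$, because $\tau_k$ has even order. So $\Gamma_k$ acts freely. Let $M$ be the quotient.

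Put $\hat E_0=E_0\times Y$. The map $\hat\tau_k$ reverses orientation and exchanges $\hat E_0$ with its complement. It therefore preserves the oriented boundary of $\hat E_0$, which descends to an integral cycle $T_0$ in $M$.

We claim that for large $k$, the mod $2$ cycles of least area homologous to $T_0$ are exactly the images of $R(\Sigma_0)\times Y$ with $R\in Z$. Cycles in this class lift to the boundaries of sets $E$ that are invariant under the translations in $\Gamma_k$ and satisfy $\hat\tau_k(E)=E^c$. Extend $r$, $F$ and the action of $Z$ trivially in the $Y$ factor. Then Lemmas \ref{barrier} and \ref{maxp} are unchanged. The translations in $\Gamma_k$ become dense in $Y$. Hence the limiting set in Lemma \ref{conv} and the limiting Jacobi field in the proof of Proposition \ref{exact} are constant along $Y$. By Lemma \ref{dense} they are then $G$-odd, and Proposition \ref{limit} and Lemma \ref{jacobi} apply to them. The rest of Section \ref{mainsection} carries over word for word, proving the claim.

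Now let $T$ be an integral cycle homologous to $T_0$, and let $[T]$ be its reduction mod $2$. By the claim, the masses satisfy
\begin{equation}
\mathbf{M}(T)\geq\mathbf{M}([T])\geq\mathbf{M}(T_0).
\end{equation}
If $T$ is mass-minimizing, both inequalities are equalities. The first then shows that $T$ and $[T]$ have the same support. The second shows that this support is the image of some $R(\Sigma_0)\times Y$, which is singular. This proves Theorem \ref{integral}.

\section{Admissible dimensions}\label{dimsection}

\begin{proof}[Proof of Corollary \ref{dims}]
Odd $d\geq9$ is covered by Theorem \ref{main}, and $d\leq7$ by Theorem \ref{federer}. For even $d$ the only spherical space forms are $\Sph^d$ and $\mathbb{RP}^d$, and only the latter has a non-zero class in codimension one. A cycle in that class lifts to the boundary of a set $E$ with $-E=E^c$. Such a set has half of the volume of $\Sph^d$. By the isoperimetric inequality the minimizers are hemispheres, whose boundaries are smooth.
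\end{proof}

Let us see what happens if $\mathbf{C}$ is replaced by the unstable cone over the Clifford torus. Take $x,y\in\mathbb{C}$ and $\ell\in\{1,2\}$, and define $\tau_k$ on $\Sph^{2\ell+3}$ by \eqref{tau}. The minimizers now behave like the surfaces of \cite{BK}:

\begin{prop}
In $\Sph^5$ and $\Sph^7$ the boundaries of the $k$-minimizers are smooth closed embedded minimal hypersurfaces, with area strictly less than that of the singular hypersurface $\{|x|=|y|\}$. After rotations, they converge to it as varifolds when $k\to\infty$.
\end{prop}

\begin{proof}
Smoothness follows from Theorem \ref{federer}. The same theorem shows that $\{|x|>|y|\}$ is not a $k$-minimizer, which gives the strict inequality.

The analog of Lemma \ref{slice} holds in $\Sph^3$. There $f_1=\frac4\pi\cos^2\theta$ and $f_2=\sin2\theta$, so $f_2(\theta_2)=1$. Since $\theta+\frac12\sin2\theta>\pi/4$ at $\theta=0.45$, we have $\theta_1<0.45$. Thus $f_1(\theta_1)>\frac4\pi(1-0.45^2)>1$. The proofs of Proposition \ref{limit} and Lemma \ref{conv} then apply, with $r^2$ in place of $r^6$.
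\end{proof}

\section{Questions}\label{questionsection}

Our value of $k$ comes from a compactness argument and is not explicit.

\begin{question}
What is the smallest order of the fundamental group of a nine-dimensional lens space with a singular mod $2$ minimizer?
\end{question}

The twist takes place along a singular set of positive dimension, so the method does not produce isolated singularities.

\begin{question}
Is there a closed locally symmetric $8$-manifold with a singular homologically area-minimizing hypersurface?
\end{question}

Finally, two cases of Question \ref{q} remain:

\begin{question}
Do singular homologically area-minimizing hypersurfaces occur in closed flat manifolds? Do they occur in closed hyperbolic manifolds?
\end{question}

\end{document}
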